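# Tight lower bounds for lossy kernels via Ruzsa–Szemerédi hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Connected Vertex Cover has $(1+\varepsilon)$-approximate kernels of size $k^{O(1/\varepsilon)}$. The paper that introduced lossy kernelization asked whether size $f(\varepsilon)k^{O(1)}$ is possible. We show that the exponent must be $\Omega(1/\varepsilon)$ unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$. The same holds for Connected Dominating Set on 2-degenerate graphs. For $d$-Hitting Set with $d\ge3$, we extend the Dell–van Melkebeek bound $k^{d-\delta}$ to approximate kernels, and we exclude size $f(d)k^{O(1)}$ even at ratio $d^{1-\delta}$. The main tool is a construction of $d$-uniform hypergraphs with $n^{d-1-\delta}$ induced matchings of linear size. In contrast, connected distance-$r$ domination has almost linear lossy kernels on nowhere dense classes, which answers a question of Siebertz.

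## 1. Introduction

We use the framework of Lokshtanov, Panolan, Ramanujan and Saurabh [15]. A feasible solution $S$ of an instance with parameter $k$ has value $\min(|S|,k+1)$. An *$\alpha$-approximate compression* (or bikernel) of size $g(k)$ is a pair of polynomial-time algorithms. The first produces an instance, of at most $g(k)$ bits, of an arbitrary optimization problem. The second lifts any $c$-approximate solution of that instance to a $c\alpha$-approximate solution of the input. Lower bounds for compressions apply in particular to kernels.

### Previous results

**Connectivity problems.** Connected Vertex Cover, Steiner Tree, and Connected Dominating Set on 2-degenerate graphs have no exact polynomial kernels unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$ [4, 7]. They have $(1+\varepsilon)$-approximate kernels of size $k^{O(1/\varepsilon)}$, $k^{2^{O(1/\varepsilon)}}$ and $k^{O(1/\varepsilon)}$, respectively [8, 15]. Lokshtanov et al. asked whether Connected Vertex Cover has an *efficient* scheme (EPSAKS), meaning one of size $f(\varepsilon)k^{O(1)}$. Siebertz [18] achieved such a bound for connected distance-$r$ domination on nowhere dense classes, and asked whether it can be made almost linear.

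**Hitting Set.** The $O(k^d)$ kernel for $d$-Hitting Set is essentially optimal among exact kernels [5], while ratio $d$ is achievable in polynomial time. Fomin et al. [11] studied what lies between these extremes. They obtained near-linear size at a ratio slightly below $d$ using randomized multi-round protocols, and noted that no lossy kernel was known to beat $O(k^d)$.

**Dominating Set.** On $d$-degenerate graphs there is a kernel with $O(k^{(d+1)^2})$ vertices [16], and an exact lower bound of $k^{(d-1)(d-3)-\delta}$ [3]. Eiben et al. [8] asked whether lossy kernels can beat the latter bound.

Lower bounds for lossy kernels in [15] concern problems with no polynomial approximate kernel at all. To my knowledge, no lower bound with exponent greater than 1 was known at a fixed ratio above 1 for any of the problems above.

### New results

Theorems 1–3 assume $\mathsf{NP}\not\subseteq\mathsf{coNP/poly}$.

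**Theorem 1.** There is an absolute constant $\xi>0$ such that, for every $0<\varepsilon\le\xi$, none of the following has a $(1+\varepsilon)$-approximate compression of size $O(k^{\xi/\varepsilon})$:

- Connected Vertex Cover;
- unweighted Steiner Tree;
- Connected Distance-$r$ Dominating Set on 2-degenerate graphs, for any fixed $r\ge1$.

So none of these has an EPSAKS. For the first problem, and for the third with $r=1$, the optimal exponent is $\Theta(1/\varepsilon)$.

**Theorem 2.**

(a) For all $d\ge3$ and $\delta>0$ there is $\varepsilon>0$ such that $d$-Hitting Set has no $(1+\varepsilon)$-approximate compression of size $O(k^{d-\delta})$.

(b) For every integer $h\ge1$ there is $\xi_h>0$ with the following property. If $\alpha\ge1$ and $\theta=\xi_h\,(d/\alpha^{1+1/h})^{1/h}\ge1$, then $d$-Hitting Set has no $\alpha$-approximate compression of size $O(k^\theta)$.

Taking $h=1$ shows that every constant ratio requires size $k^{\Omega(d)}$. Taking $h\ge1/\delta$ excludes size $f(d)k^{O(1)}$ at ratio $d^{1-\delta}$.

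**Theorem 3.** For all $d\ge3$ and $\delta>0$ there is $\varepsilon>0$ such that Dominating Set on $d$-degenerate graphs has no $(1+\varepsilon)$-approximate compression of size $O(k^{(d-1)^2+1-\delta})$.

This answers the question of [8] negatively for ratios close to 1, and also improves the exact bound of [3].

The next two theorems are unconditional. A matching in a hypergraph is *induced* if its vertex set contains no other edge.

**Theorem 4.** For all $d\ge3$, $\delta>0$ and sufficiently large $n$, there is a $d$-uniform hypergraph on $n$ vertices whose edges split into at least $n^{d-1-\delta}$ induced matchings, each with $\Omega_{d,\delta}(n)$ edges.

The exponent $d-1$ is optimal, by counting edges. For graphs, the best known construction has $n^{\Omega(1/\log\log n)}$ such matchings [10].

**Theorem 5.** For every nowhere dense class, every $r\ge1$ and all $\varepsilon,\delta>0$, Connected Distance-$r$ Dominating Set has a $(1+\varepsilon)$-approximate bikernel of size $O(k^{1+\delta})$.

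### Method

We store many SAT instances in a table inside one instance with a small optimum. A solution names a row and claims its contents. Constraints of constant size compare the claim with the table.

To create a gap, a false claim must fail linearly many disjoint comparisons. Each comparison must also be inactive when another row is named. It must therefore identify one row among polynomially many, without error, from a constant number of bits. Section 2 builds an encoding that allows this. Section 3 combines it with PCPs of proximity, and Sections 4 and 5 derive the lower bounds. Section 6 proves Theorem 5.

## 2. Locally identifiable codes

A *$(q,g,e)$-family* is a sequence of maps $E:I\to\Sigma^n$, where the alphabet $\Sigma$ is fixed and $n$ runs through a geometric progression. Each index $i\in I$ has a list of $\mu$ pairwise disjoint $q$-subsets of $[n]$, called its *blocks*. We require:

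1. $q\mu=(1-o(1))n$.
2. If $j\ne i$, then $E(j)$ differs from $E(i)$ in at least $g$ positions of every block of $i$.
3. $I$ is the set of all binary strings of some length $O(\log n)$, and $|I|=\Omega(n^e)$.
4. The blocks, and a circuit of size $n^{1+o(1)}$ for $E$, can be constructed in time $n^{O(1)}$.

Three random variables without finite means can have different constant sums under two couplings with the same marginals. The phenomenon goes back to Simons [19], and the coupling used below is due to Puccetti, Rigo, Wang and Wang [17]. What matters here is that it needs only $O(1)$ coin flips on average.

**Lemma 6.** Let $L=2^{4\ell}$. There are maps $Y_1,Y_2,Y_3:[L]\to\mathbb Z^\ell$ such that every $f\in\{0,1\}^\ell$ has at least $(1-2/\ell)L$ representations
$$f=Y_1(s_1)+Y_2(s_2)+Y_3(s_3),$$
no two of which have the same $s_1$, the same $s_2$, or the same $s_3$. All of this is computable in time $2^{O(\ell)}$.

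*Proof.* Flip a fair coin until it shows heads, let $\nu$ be the number of tails, and flip once more. Split the bit $0$ into the three shares
$$(2^\nu,\ 2^\nu,\ -2^{\nu+1}).$$
Split the bit $1$, according to the last flip, into
$$(2^{\nu+1},\ 1,\ -2^{\nu+1})\quad\text{or}\quad(1,\ 2^{\nu+1},\ -2^{\nu+1}).$$
The shares sum to the bit. For either bit, each of the first two shares equals $2^a$ with probability $2^{-a-1}$, for all $a\ge0$. Thus the law of each single share does not depend on the bit.

Split the coordinates of $f$ independently. Let $\pi_j$ be the law of the $j$-th share vector, which does not depend on $f$. Let $Y_j$ list each vector $y$ exactly $\lfloor L\pi_j(y)\rfloor$ times, padded with zero vectors to length $L$.

The total number of flips has mean $3\ell$ and variance $2\ell$. By Chebyshev's inequality it is at most $4\ell$ with probability at least $1-2/\ell$. For each outcome using $t\le4\ell$ flips, take $2^{4\ell-t}$ copies of its triple of share vectors. This gives at least $(1-2/\ell)L$ triples. The number of them with $j$-th member $y$ is an integer at most $L\pi_j(y)$. They can therefore be assigned distinct entries of $Y_j$. ∎

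The next proof also uses Behrend's restriction to a sphere [1], and a colouring by inner products as in [10].

**Proposition 7.** For all $d\ge3$ and $\delta>0$ there is a $(d,1,d-1-\delta)$-family.

*Proof.* Fix a large integer $M$ and let $m\to\infty$. Put $P=\{0,\dots,M-1\}^m$ and $\ell=(d-1)m$. Take $L,Y_1,Y_2,Y_3$ from Lemma 6, and set $Y_j=0$ for $j>3$.

*Positions.* The positions are the triples $p=(j,x,s)\in[d]\times P\times[L]$, so $n=d(16^{d-1}M)^m$. View $\mathbb Z^\ell$ as $d-1$ copies of $\mathbb Z^m$, numbered $2,\dots,d$. Let $\iota_j(x)$ be the vector with $x$ in copy $j$ and zeros elsewhere. Assign a vector $w_p\in\mathbb Z^\ell$ to each position:
$$w_{(1,x,s)}=-(x,\dots,x)+MY_1(s),\qquad w_{(j,x,s)}=\iota_j(x)+MY_j(s)\quad(j\ge2).$$

*Blocks.* Let $u=(u_2,\dots,u_d)\in P^{d-1}$. For each $x_1\in P$, write
$$x_1+u_j=x_j+Mf_j,\qquad x_j\in P,\quad f_j\in\{0,1\}^m.$$
For each representation $(s_1,s_2,s_3)$ of $f=(f_2,\dots,f_d)$ from Lemma 6, form the block $\{(j,x_j,s_j):j\in[d]\}$, where $s_j=s_1$ for $j>3$.

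Each map $x_1\mapsto x_j$ is a bijection, so the blocks of $u$ are disjoint. There are at least $(1-2/\ell)n/d$ of them, and we keep the same number for every $u$. Each block $B$ of $u$ satisfies
$$\sum_{p\in B}w_p=(x_j-x_1+Mf_j)_{j=2}^d=u.\tag{1}$$

*Indices.* The number of $z\in\mathbb Z^m$ with $\|z\|^2<m$ is at most
$$\exp(m)\Big(\sum_{a\in\mathbb Z}\exp(-a^2)\Big)^m<5^m.$$
Greedily choose at least $(M/5)^m$ points of $P$ at pairwise squared distance at least $m$. Keep those with the most popular norm, and round their number down to a power of two. The resulting set $U_0$ has size at least $(M/5)^m/(2mM^2)$.

Identify $I$ with $U_0^{d-1}$. If $M$ is large enough, then $|I|\ge n^{d-1-\delta}$ for large $m$. Put $Q=\ell M^2$. Distinct $u,v\in I$ have equal norms, so
$$\langle u,u-v\rangle=\tfrac12\|u-v\|^2\in[m/2,\ Q/2].\tag{2}$$

*Encoding.* Divide $\mathbb R/Q\mathbb Z$ into half-open arcs of length $m/(2d)$. There are $2d(d-1)M^2$ arcs, a constant number, and they form the alphabet. Let $E(u)_p$ be the arc containing $\langle w_p,u\rangle$.

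Suppose that $E(v)$ agrees with $E(u)$ on a block $B$ of $u$. For each $p\in B$, the number $\langle w_p,u-v\rangle$ is at distance less than $m/(2d)$ from $Q\mathbb Z$. By (1), $\langle u,u-v\rangle$ is at distance less than $m/2$ from $Q\mathbb Z$. By (2), $u=v$.

A circuit obtains $u$ from its binary name by $d-1$ lookups in a list of $|U_0|\le n$ vectors. It then needs $m^{O(1)}$ gates per position. The whole construction takes time $2^{O(m)}=n^{O(1)}$. ∎

**Proof of Theorem 4.** Apply Proposition 7 with $\delta/2$. On the vertex set $[n]\times\Sigma$, let the $i$-th matching consist of the sets $\{(p,E(i)_p):p\in B\}$, where $B$ is a block of $i$. If such an edge lies in the vertex set of the $j$-th matching, then $E(j)$ agrees with $E(i)$ on $B$, so $j=i$. Adding isolated vertices gives every sufficiently large order. ∎

**Corollary 8.** For every integer $c\ge1$ there is a $(6c,c+1,c)$-family whose alphabet does not depend on $c$.

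*Proof.* Take a $(3,1,1)$-family $E_0$ and identify its index set with a finite field. The new indices are the polynomials of degree less than $c$. Evaluate a polynomial at $2c$ fixed points and concatenate the $E_0$-encodings of the values. Its $t$-th block is the union of the $t$-th blocks of these values. Two distinct polynomials differ at $c+1$ or more of the points, which gives property 2. The other properties are inherited. ∎

## 3. A composition with a linear gap

We use four known results.

**(F1) Oracle protocols [5].** Let $T(s)$ be polynomially bounded. Suppose that a polynomial-time player can decide whether at least one of $T(s)$ SAT instances of length $s$ is satisfiable, while sending $O(T(s))$ bits to an unbounded cooperating oracle that does not see the input. Then $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.

**(F2) PCPs of proximity [2, 6].** For every $\zeta>0$ there are $\rho>0$ and a polynomial-time algorithm that turns a circuit of size $s$ into a 3-CNF with at most $s^{1+o(1)}$ clauses. Its variables include the inputs of the circuit. Every accepted input extends to a satisfying assignment. Every assignment violating less than a $\rho$ fraction of the clauses agrees with some accepted input on all but a $\zeta$ fraction of the input bits.

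**(F3) Good codes [20].** There is $\gamma\in(0,1)$ such that, for all large $n$, one can construct in polynomial time a circuit of size $O(n)$ computing a code $D:\{0,1\}^{\lfloor\gamma n\rfloor}\to\{0,1\}^n$ of distance at least $\gamma n$.

**(F4) Superconcentrators [12].** One can construct in polynomial time a graph with $t$ terminals and $O(t)$ vertices and edges such that the following holds. Any two disjoint sets of $a$ terminals are joined by $a$ disjoint paths with no terminal in their interiors. (Identify corresponding inputs and outputs of a linear-size superconcentrator.)

### Checkers

Fix a $(q,g,e)$-family. Put $V=[n]\times\Sigma\times\{0,1\}$. For an index $i$ and a message $z$ of $D$, define the *word*
$$S(i,z)=\{(p,E(i)_p,D(z)_p):p\in[n]\}\subseteq V.$$
A *table* is a list of messages $(z_i)_{i\in I}$. The word $S(i,z)$ is *true* if $z=z_i$, and *false* otherwise. Its element at position $p$ is *wrong* if $D(z)_p\ne D(z_i)_p$. A false word has at least $\gamma n$ wrong elements.

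A *checker* with constants $\beta,\lambda\in(0,1]$ is a polynomial-time algorithm that takes a table and outputs:

- a family of nonempty subsets of $V$, called *demands*;
- a family of sets of demands, called *bundles*;
- an integer $b$ with $0\le b\le n$.

For $S\subseteq V$, let $\operatorname{cost}(S)$ be the least number of bundles that together include every demand contained in $S$, or $\infty$ if this is impossible. For large $n$ we require:

**(C1)** $\operatorname{cost}(S)\le b$ for every true word $S$.

**(C2)** $\operatorname{cost}(S')+\lambda|S\setminus S'|\ge b+\beta\lambda n$ for every false word $S$ and every $S'\subseteq S$.

**Lemma 9.** Fix a family, a checker and a sufficiently large constant $A$. Let $n=\Theta(s^A)$ be a length in the family. Given $T=|I|\lfloor\gamma n/s\rfloor$ SAT instances of length $s$, one can construct in polynomial time a table, an integer $K=n^{o(1)}$ and a 3-CNF $\Psi$ with the following properties.

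The formula has $N$ variables, including $y_{v,\kappa}$ for $v\in V$ and $\kappa\in[K]$. It contains the clause $x\vee\bar x$ for every variable $x$. It has at most $\Delta Kn$ clauses, where $\Delta$ depends only on $\beta$ and $|\Sigma|$.

Define a Set Cover instance $J$ as follows.

- Its elements are the clauses of $\Psi$ and, for each demand $F$ and each $\kappa$, the clause $F_\kappa=\bigvee_{v\in F}\bar y_{v,\kappa}$.
- Each literal gives a set, consisting of the clauses that contain it.
- Each bundle $\mathcal B$ and each $\kappa$ give the set $\{F_\kappa:F\in\mathcal B\}$.

If some input instance is satisfiable (the *yes case*), then $\operatorname{opt}(J)\le N+Kb$. Otherwise (the *no case*),
$$\operatorname{opt}(J)\ge N+Kb+\beta\lambda Kn/2.$$

*Proof.* Store $\lfloor\gamma n/s\rfloor$ instances in each message $z_i$. Consider a circuit whose inputs are the indicator vector of a set $S\subseteq V$, an index $i$, a message $z$, a pointer to an instance stored in $z$, and a truth assignment. It accepts if $S=S(i,z)$ and the assignment satisfies that instance. The circuit does not depend on the table. For large $A$, it has size $n^{1+o(1)}$ and at most $2|V|=4|\Sigma|n$ inputs.

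Apply (F2) with $\zeta=\beta/(8|\Sigma|)$, obtaining $m_0$ clauses. Put $K=\lceil m_0/n\rceil$. Repeat every clause $\lceil3Kn/(\rho m_0)\rceil$ times, and call the result $\Psi_0$. It has $O(Kn/\rho)$ clauses. Any assignment violating at most $2Kn$ of them differs from some accepted input in at most $\beta n/2$ input bits.

For each variable of $\Psi_0$, take a graph from (F4), called its *cloud*, with one terminal per occurrence. If the variable is the input indicating $v\in V$, give the cloud $K$ further terminals $y_{v,\kappa}$. The vertices of the clouds are the variables of $\Psi$. Its clauses are:

- the clauses of $\Psi_0$, with each occurrence replaced by its terminal;
- the two implications expressing equality along each cloud edge;
- all clauses $x\vee\bar x$.

*Yes case.* Suppose that $z_i$ contains a satisfiable instance. Then $\Psi$ has a satisfying assignment in which $y_{v,\kappa}$ is true exactly when $v\in S(i,z_i)$. Its $N$ true literals cover everything except the clauses $F_\kappa$ with $F\subseteq S(i,z_i)$. By (C1), $Kb$ further sets cover these.

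*No case.* Any cover contains a literal of every variable. Call a variable *doubled* if the cover contains both its literals, and let $t$ be the number of doubled variables. If $t>2Kn$, the bound follows from $b\le n$. So assume $t\le2Kn$.

Each undoubled variable has a truth value, and adjacent undoubled variables have the same value. In each cloud take a majority value of the undoubled terminals. Call a terminal *faulty* if it is doubled or has the other value. By (F4), the minority terminals are joined to majority terminals by disjoint paths. Each path has a doubled interior vertex, which is not a terminal. Hence at most $t$ terminals are faulty in total.

The majority values violate only clauses of $\Psi_0$ that have a faulty terminal, and there are at most $t$ such clauses. So these values differ from an accepted input in at most $\beta n/2$ input bits. Let $S=S(i,z)$ be the word of that input. The message $z$ contains a satisfiable instance, so $S$ is false.

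Let $S_\kappa$ consist of the $v\in S$ for which $\bar y_{v,\kappa}$ is not in the cover. Then
$$\sum_\kappa|S\setminus S_\kappa|\le t+\beta Kn/2.$$
The clauses $F_\kappa$ with $F\subseteq S_\kappa$ must be covered by bundles. By (C2) and $\lambda\le1$, the cover has size at least
$$N+t+K(b+\beta\lambda n)-\lambda(t+\beta Kn/2)\ \ge\ N+Kb+\beta\lambda Kn/2.\qquad∎$$

**Corollary 10.** Suppose that $J$ can be transformed in polynomial time into an instance of a minimization problem $\Pi$ and a number $\tau\le n^{R+o(1)}$. Suppose also that the optimum is at most $\tau$ in the yes case and greater than $\alpha\tau$ in the no case. If $\Pi$ has an $\alpha$-approximate compression of size $O(k^\theta)$ with $\theta R<e+1$, then $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.

*Proof.* Put $k=\lceil\alpha\tau\rceil$. Send the compressed instance to the oracle, receive an optimal solution, and lift it. The result has size at most $\alpha\tau$ exactly in the yes case. We have sent at most $n^{\theta R+o(1)}$ bits, while $T=\Omega(n^{e+1-1/A})$. For large $A$, (F1) applies. ∎

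## 4. Ratios close to 1

### Proof of Theorem 2(a)

Use a $(d,1,d-1-\delta/2)$-family. The demands are all subsets of $V$ of size at most $d$ that lie in no true word. There are no bundles, $b=0$ and $\lambda=1$. Then (C1) is immediate.

Let $S(i,z)$ be false. The blocks of $i$ cover all but $o(n)$ positions, so at least $\gamma n/(2d)$ of them carry a wrong element. The restriction of $S(i,z)$ to such a block is not contained in $S(i,z_i)$. By property 2 of the family, it is not contained in any other true word either. These restrictions are disjoint demands, so (C2) holds with $\beta=\gamma/(2d)$.

Now $J$ asks for a smallest set of literals meeting every clause, and clauses have size at most $d$. This is an instance of $d$-Hitting Set. Since $N\le\Delta Kn$, Corollary 10 applies with $\tau=N$, $R=1$ and $\alpha=1+\beta/(3\Delta)$. ∎

### A weight criterion

To verify (C2) for a false word $S$, it suffices to give nonnegative weights to the demands contained in $S$ so that:

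- their total weight is at least $b+\beta\lambda n$;
- each bundle has weight at most 1;
- the demands containing any one element have total weight at most $\lambda$.

Indeed, the demands inside $S'$ then have weight at least $b+\beta\lambda n-\lambda|S\setminus S'|$, and at least that many bundles are needed to cover them.

### Proof of Theorem 1

Use the $(6c,c+1,c)$-family. The demands are the singletons of $V$, which we identify with their elements. Every single demand forms a bundle. In addition, for each $i$ and each block of $i$, the $6c$ elements of $S(i,z_i)$ on that block form a bundle. Then (C1) holds with
$$b=\mu+(n-6c\mu)=n/(6c)+o(n).$$

Let $S=S(i,z)$ be false. Give its wrong elements weight $\lambda=1/(5c)$ and its other elements weight $1/(6c)$. A bundle from $i$ contains no wrong element. A bundle from $j\ne i$ contains fewer than $5c$ elements of $S$. So every bundle has weight at most 1. The total weight is at least $n/(6c)+\gamma\lambda n/6$. Hence (C2) holds with $\beta=\gamma/7$.

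Neither $\beta$ nor $\Sigma$ depends on $c$, so neither does $\Delta$. Thus $J$ has $u=O(Kn)$ elements, $N+Kb=O(Kn)$, and the gap is $\Omega(Kn/c)$, all with absolute constants.

We finish with standard gadgets (compare [4, 7]). Take the element–set incidence graph of $J$ and add an apex adjacent to all sets. Call the apex and the elements *terminals*. A vertex set containing all terminals is connected exactly when its set vertices form a cover.

*Steiner Tree.* The optimum number of edges is $u+\operatorname{opt}(J)$.

*Connected Vertex Cover.* Attach a leaf to every terminal. The terminals form a vertex cover, and every connected vertex cover contains them. The optimum is $u+1+\operatorname{opt}(J)$.

*Connected distance-$r$ domination.* Instead, subdivide every incidence edge once and attach a path of length $r$ to every terminal. Deleting the subdivision vertices leaves a forest, so the graph is 2-degenerate. The terminals $r$-dominate the graph, and every connected $r$-dominating set contains them. Connecting an element to the apex requires one of its subdivision vertices together with the adjacent set vertex. The optimum is $2u+1+\operatorname{opt}(J)$.

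In each case $\tau=O(Kn)$, and the optimum in the no case exceeds $(1+\xi/c)\tau$ for an absolute $\xi>0$. Given $\varepsilon\le\xi$, take $c=\lfloor\xi/\varepsilon\rfloor$. Then $\varepsilon\le\xi/c$ and $\xi/\varepsilon<c+1$, so Corollary 10 applies with $R=1$. ∎

### Proof of Theorem 3

Concatenate $d-1$ independently chosen codewords from a $(d,1,d-1-\delta/d)$-family. Let the $t$-th block be the union of their $t$-th blocks, which we call its *parts*. This gives a family with $q=d(d-1)$, $g=1$ and $e>(d-1)^2-\delta$.

The demands are the sets $\{(p,E(i)_p,a_p):p\in B\}$, where $i\in I$, $B$ is a part of a block of $i$, and $a\in\{0,1\}^B$. By property 2 of the original family, a word $S(i,z)$ contains exactly one demand for each part of each block of $i$, and no others. For each $i$ and each block of $i$, let the $d-1$ demands of $S(i,z_i)$ on that block form a bundle. Then (C1) holds with $b=\mu$.

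Let $S=S(i,z)$ be false. Give a demand in $S$ weight $1/(d-2)$ if it contains a wrong element, and weight $1/(d-1)$ otherwise. A bundle from $i$ has no demand of the first kind. A bundle from $j\ne i$ has at most $d-2$ demands in $S$. So every bundle has weight at most 1. The demands in $S$ are disjoint, and at least $\gamma n/(2d)$ are of the first kind. Hence (C2) holds with $\lambda=1$ and $\beta=\gamma/(2d^3)$.

Take the incidence graph of $J$, add an apex adjacent to all sets, and attach a leaf to the apex. Some minimum dominating set contains the apex, and any element in it can be replaced by a set containing that element. So the domination number is $\operatorname{opt}(J)+1$.

Bundle vertices have degree $d$. After their removal, element vertices have degree at most $d$. Removing those leaves a star, so the graph is $d$-degenerate. Since the gap is a constant fraction of $\tau=N+Kb+1$, Corollary 10 applies with $R=1$. ∎

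## 5. Large ratios: proof of Theorem 2(b)

### A gap independent of the clause size

Use the $(6c,c+1,c)$-family and put $w=6c+1$. The demands are all subsets of $V$ of size at most $w$ that lie in no true word. There are no bundles. Take $b=0$, $\lambda=1$ and $\beta=\min(\gamma,1/7)$.

To check (C2), delete fewer than $\beta n$ elements from a false word $S(i,z)$. Since $(c+1)\mu>n/7$, some block of $i$ loses at most $c$ elements. Its remaining elements lie in no true word with index other than $i$. Adding one surviving wrong element gives a demand.

Let $\Phi$ be the CNF formed by all elements of $J$. It has $N$ variables, has clauses of size at most $w$, and contains every clause $x\vee\bar x$. In the yes case it is satisfiable. In the no case:

> (∗) Every set of literals meeting all clauses contains both literals of at least $\eta N$ variables.

Here $\eta=\beta/(2\Delta)$ is an absolute constant.

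### Parameters

Put
$$a=\big\lceil h(5\alpha)^{1/h}/\eta\big\rceil,\qquad c=\big\lfloor\tfrac17(d/2a)^{1/h}\big\rfloor.$$
Since $a=O_h(\alpha^{1/h})$, we can choose $\xi_h$ so that $\theta\le(d/2a)^{1/h}/(14a)$. As $\theta\ge1$, this gives $c\ge2a$. Consequently
$$2a\theta<c+1,\qquad w\ge2a,\qquad d\ge2aw^h.\tag{3}$$

### The instance

A *node* is a sequence $\sigma$ of at most $2a$ literals, and its weight is $N^{2a-|\sigma|}$. A *tree at $\sigma$* is a tree of nodes rooted at $\sigma$, in which the children of each internal node $\pi$ are $\{\pi l:l\in C\}$ for some clause $C$ of $\Phi$. A single node is a tree. The sets to be hit are the leaf sets of the trees at the empty sequence that have at most $d$ leaves. There are polynomially many, because $a$ and $d$ are constants.

To remove the weights, replace each node by as many copies as its weight. Replace each set by all choices of one copy of each of its nodes. A collection of copies hits all the new sets exactly when the nodes whose copies are all chosen form a hitting set. So the optimum is unchanged, and we analyse the weighted instance.

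In the yes case, choose all sequences of literals that are true under a fixed satisfying assignment. Following true literals from the root of any tree leads to a chosen leaf. The total weight is
$$\tau=(2a+1)N^{2a}.$$

### The no case

Let $X$ be a hitting set. Let $\phi(\sigma)$ be the least number of leaves of a tree at $\sigma$ with no leaf in $X$, capped at $d$. If there is no such tree, put $\phi(\sigma)=d$. Then $\phi(\varnothing)=d$, and $\phi(\sigma)=1$ for $\sigma\notin X$. Joining trees shows that, for $|\sigma|<2a$ and every clause $C$,
$$\phi(\sigma)\le\sum_{l\in C}\phi(\sigma l).\tag{4}$$

Define
$$W(\sigma)=1+\sum_{\pi\in X,\ \sigma\text{ a prefix of }\pi}N^{|\sigma|-|\pi|}.$$
The weight of $X$ is $N^{2a}(W(\varnothing)-1)$. For $\sigma\in X$ with $|\sigma|<2a$,
$$W(\sigma)=\frac1N\sum_x\big(W(\sigma x)+W(\sigma\bar x)\big).\tag{5}$$

**Claim 1.** If $|\sigma|=2a-t$, then $W(\sigma)\ge\min(\phi(\sigma),t+1)$.

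This is clear if $t=0$ or $\sigma\notin X$. Otherwise, induction and (4) for the clause $x\vee\bar x$ show that each summand in (5) is at least
$$\min(\phi(\sigma x),t)+\min(\phi(\sigma\bar x),t)\ \ge\ \min(\phi(\sigma),t+1).$$
Here we used $\phi\ge1$. This proves Claim 1.

For real $m\ge0$, define $\psi_0(m)=\min(m,a)$ and
$$\psi_{t+1}(m)=(1-\eta)\psi_t(m)+\eta\big(\psi_t(m/w)+\psi_t(m-m/w)\big).$$
By induction, each $\psi_t$ is concave and nondecreasing, and $0\le\psi_t(m)\le m$. In particular, it is subadditive.

**Claim 2.** If $|\sigma|=a-t$ with $0\le t\le a$, then $W(\sigma)\ge\psi_t(\phi(\sigma))$.

Claim 1 gives the case $t=0$, and the case $\sigma\notin X$ is clear. Otherwise put $m=\phi(\sigma)$. By induction, (4) and subadditivity, every summand in (5) is at least $\psi_{t-1}(m)$.

By (4), the literals $l$ with $\phi(\sigma l)\ge m/w$ meet every clause. By (∗), at least $\eta N$ variables $x$ have both $\phi(\sigma x)\ge m/w$ and $\phi(\sigma\bar x)\ge m/w$. These two numbers sum to at least $m$. By monotonicity and concavity, the summand for such an $x$ is at least $\psi_{t-1}(m/w)+\psi_{t-1}(m-m/w)$. Averaging proves Claim 2.

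Monotonicity also gives
$$\psi_{t+1}(m)\ge\psi_t\big((1-1/w)m\big)+\eta\,\psi_t(m/w).$$
Apply this $a$ times, and keep the terms that use the second summand exactly $h$ times. By (3), $dw^{-h}(1-1/w)^{a-h}\ge a$. Therefore
$$W(\varnothing)\ge\psi_a(d)\ge\binom ah\eta^h a\ge(a\eta/h)^h a\ge5a\alpha.$$
So $X$ has weight at least $(5a\alpha-1)N^{2a}>\alpha\tau$. By (3), Corollary 10 applies with $R=2a$. ∎

## 6. Almost linear size on nowhere dense classes

We now prove Theorem 5. As in [8, 18], we first reduce the set of vertices that must be dominated, and then keep representatives of small connected sets. The first step uses an *approximate* domination core, which allows almost linear size.

We may assume that the class is closed under subgraphs and that $G$ is connected. Below, "dominates" means "$r$-dominates". The notation $x^{o(1)}$ denotes a bound that can be made $O(x^{\delta'})$ for any prescribed $\delta'>0$.

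For $v\notin X\subseteq V(G)$, the *$p$-profile* of $v$ records, for each $x\in X$, the length of a shortest $v$–$x$ path meeting $X$ only in $x$, provided this length is at most $p$. The recorded vertices form the *$p$-projection* of $v$. In an ordered graph, $u$ is *weakly $p$-reachable* from $v$ if $u$ is the least vertex on some $v$–$u$ path of length at most $p$.

We use the following facts for fixed $r$ and $p$. All the objects are computable in polynomial time.

- **(N1)** [14] For $t\ge2$, every $A\subseteq V(G)$ has a *$t$-core* $A'\subseteq A$ of size $t^{O(1)}$. This means that every set of at most $t$ vertices dominating $A'$ also dominates $A$.
- **(N2)** [13] Every $n$-vertex graph in the class has an order in which each vertex weakly $p$-reaches $n^{o(1)}$ vertices. In particular, it has at most $n^{1+o(1)}$ edges.
- **(N3)** [9] There are at most $|X|^{1+o(1)}$ distinct $p$-profiles on $X$.
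- **(N4)** [9] Every set $Z$ has a superset $X$ of size $|Z|^{1+o(1)}$ on which all $p$-projections have size at most $|Z|^{o(1)}$.

We also use two elementary facts (see [18]).

- **(E1)** A connected graph on $n$ vertices is covered by at most $n/t+1$ subtrees, each with at most $2t$ vertices, of total order at most $(1+1/t)n+1$.
- **(E2)** If a set $D$ with $c$ components dominates a connected set $Y$, then one can find a connected set of size at most $|D|+2r(c-1)$ that dominates $Y$.

For (E2), discard the components that dominate nothing in $Y$. Then repeatedly join two components that dominate equal or adjacent vertices of $Y$.

Fix a small $\eta>0$ and put $t=\lceil1/\eta\rceil$. If the optimum is below $t$, find it by brute force. If it exceeds $k$, every feasible solution has optimal value. We may therefore assume that it lies between $t$ and $k$. If a size bound below fails, we output a trivial instance and lift to $V(G)$.

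### Step 1: an approximate core

We construct a connected set $Z$ of size $k^{1+o(1)}$ with the following property.

> (†) Every set $D$ of size at most $k$ that dominates $Z$ can be extended to dominate $G$, in polynomial time, by adding at most $\eta|D|$ vertices.

Let $A$ be a $2k$-core of $V(G)$. By (N3), there are $k^{O(1)}$ distinct sets $N_r[v]\cap A$. For each of them, choose one vertex $v$ realizing it, together with shortest paths from $v$ to its members. The union is a subgraph $H$ on $k^{O(1)}$ vertices that contains $A$. By (N2), order $H$ so that each vertex weakly $2r$-reaches at most $w=k^{o(1)}$ vertices.

For $a\in A$, let $c(a)$ be the least vertex of $N_r^H[a]$. Partition $A$ into classes $A_c=\{a:c(a)=c\}$. If $v\in N_r^H[a]$, then shortest paths from $v$ to $a$ and from $a$ to $c(a)$ stay in $N_r^H[a]$. So $c(a)$ is weakly $2r$-reachable from $v$. By the choice of $H$, each vertex of $G$ therefore dominates members of at most $w$ classes. In particular, there are at most $wk$ classes.

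Let $Z$ be the union of $\lceil w/\eta\rceil$-cores of the classes. Its size is $k^{1+o(1)}$. If $D$ dominates $Z$ but not $A_c$, then more than $w/\eta$ vertices of $D$ dominate members of $A_c$. This happens for at most $\eta|D|$ classes. Add $c$ to $D$ for each such class. The result has size at most $2k$ and dominates $A$, so it dominates $G$. This proves (†).

The set $Z$ has a Steiner tree on at most $k+r|Z|$ vertices. Replace $Z$ by the vertex set of a 2-approximate Steiner tree. This makes $Z$ connected and preserves (†).

### Step 2: representatives

Extend $Z$ to $X$ by (N4), with $p=r+2t$. A *piece* is a connected set of at most $2t$ vertices in $G-X$. Its *type* consists of its size and the set of $r$-profiles of its vertices.

All profiles in a piece are supported on the $p$-projection $M$ of any one of its vertices. There are $k^{1+o(1)}$ choices of $M$, each of size $k^{o(1)}$. Applying (N3) to $M$ in $G-(X\setminus M)$ shows that $k^{o(1)}$ profiles are supported on $M$. Since $t$ is constant, there are $k^{1+o(1)}$ types.

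Keep $X$, one piece of each type, and paths realizing the profiles of the vertices in these pieces. Let $G'$ be the induced subgraph on the kept vertices. It has size $k^{1+o(1)}$. As in [18], the output instance has parameter $k$ and asks for a connected set dominating $Z$ in $G'$.

Single vertices outside $X$ are pieces, so every profile is realized in $G'$. It follows that $G'$ preserves all distances at most $r$ between vertices of $X$. To see this, split a path at its vertices in $X$, and replace each segment that has an interior vertex by using that vertex's profile. Consequently, a kept piece dominates in $G'$ every vertex of $X$ that a piece of the same type dominates in $G$.

### Step 3: the approximation ratio

Cover an optimal solution $D^*$ by subtrees as in (E1). In each subtree $T$, replace every component of $T-X$ by the kept piece of its type. Profiles record adjacency to $X$, so each subtree becomes a connected set that is no larger. The union dominates $Z$ in $G'$. By (E2) and $|D^*|\ge t$, the output instance has optimum at most $(1+O(r\eta))|D^*|$.

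To lift a solution $D$ with $|D|\le k$, apply (†) and then (E2) with $Y=V(G)$. This increases its size by a factor $1+O(r\eta)$. If $|D|>k$, return $V(G)$, whose value is at most $k+1$. Taking $\eta$ sufficiently small in terms of $\varepsilon/r$ proves Theorem 5. ∎

## 7. What remains open

Theorems 2(a) and 4 do not cover $d=2$. The coupling in Lemma 6 needs three shares, because the marginals of two random variables determine the expectation of their sum whenever it exists [19]. Thus the cases of Vertex Cover and of Ruzsa–Szemerédi graphs remain open; a link between them appears in [11]. The optimal dependence on $\alpha$ in Theorem 2(b) is also open.
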